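\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\O{{\mathcal O}}
\def\I{{\mathcal I}}
\def\KK{\overline{K}}
\def\hn{h_{\mathrm{nv}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rank}{rank}

\title[A Hadamard quotient theorem for self-morphisms]
{A Hadamard quotient theorem for self-morphisms of projective varieties}
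\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a surjective self-morphism of a normal projective variety $X$ over a number field,
$x$ a point with Zariski dense orbit, and $R$ a rational function on $X$.
Suppose that $R(f^{n}(x))$ is an $S$-integer for a set of $n$ of positive density.
We prove that each pole of $R$ is either totally periodic, or vertical for an invariant fibration
on whose base the orbit has negligible height.
The second alternative cannot be omitted in general, and it does not occur when $f$ is polarized.
This is a nonlinear counterpart of the Hadamard quotient theorem for linear recurrences.
It is unconditional and needs no assumption on the dimension, the dynamical degrees, or the growth of heights.
The main step is a bound for generalized greatest common divisors along orbits of arbitrary self-morphisms.
\end{abstract}

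\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $K$ is a number field, $X$ is a normal projective geometrically irreducible variety over $K$
of dimension $N\geq1$, and $f\colon X\longrightarrow X$ is a surjective (hence finite) morphism.
We fix a point $x\in X(K)$ with Zariski dense orbit and write $x_{n}=f^{n}(x)$.
The letter $S$ always stands for a finite set of places of $K$ containing the archimedean ones,
and $\O_{S}$ is the ring of $S$-integers.

\begin{que}\label{mainQ}
For which rational functions $R\in K(X)$ is there an $S$ such that $R(x_{n})\in\O_{S}$
for all $n$, or for a positive proportion of $n$?
\end{que}

We have not seen the question stated in this generality, but two cases of it are classical.
When $f$ is induced by a linear map, $R(x_{n})$ is a quotient of two linear recurrences.
Pisot conjectured that such a quotient is again a linear recurrence if all its terms are integers.
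This is the Hadamard quotient theorem, proved by van der Poorten \cite{vdp} following an outline of Pourchet.
Corvaja and Zannier \cite{cz02} later treated quotients with infinitely many integral terms.
When $X=\P^{1}$ and $\deg f\geq2$, the answer is given by Silverman's theorem on integer points in orbits \cite{sil93}:
the poles of $R$ must be exceptional points of $f$.

For nonlinear maps in higher dimension, most earlier work concerns points that are integral with respect to a divisor.
Levin and Yasufuku \cite{ly19} studied them on $\P^{2}$ under the Lang--Vojta conjecture, and
Huang and Xie \cite{hx} obtained unconditional results on runs of consecutive integral points.
Bell, Chen, and Hossain \cite{bch} described the case where the values $R(x_{n})$ are $S$-units.
The condition in Question \ref{mainQ} is weaker than these.
If $R=G/F$, it says that $F(x_{n})$ divides $G(x_{n})$, so the orbit may meet the divisor $F=0$ modulo any prime,
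provided it does so on the locus $F=G=0$.
Results on simultaneous divisibility such as \cite{cz10} require divisors in general position,
and the preimages of a divisor need not be in general position.

One therefore has to bound the height $h_{Y}(x_{n})$ of a subscheme $Y$ of codimension two, which is
a generalized greatest common divisor in the sense of \cite{sil05}.
The model for such bounds is the theorem of Bugeaud, Corvaja, and Zannier on $\gcd(a^{n}-1,b^{n}-1)$ \cite{bcz}.
Huang \cite{huang} obtained a bound for split maps under Vojta's conjecture.
Matsuzawa \cite{ma25} obtained one for generic orbits whose arithmetic degree exceeds $d_{c}(f)^{1/c}$,
where $c$ is the codimension of $Y$ and $d_{c}(f)$ is the $c$-th dynamical degree.
This inequality never holds for polarized maps or for maps of zero entropy.

We prove a gcd bound for every $f$, outside a set of $n$ of density zero, and use it to answer Question \ref{mainQ}
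up to denominators of negligible size.
For polarized maps, in particular for all self-morphisms of $\P^{N}$ of degree at least two, the answer is exact.
Two notions are needed for the statements.

\subsection{Negligible functions}

By the \emph{density} of $T\subset\Z_{\geq0}$ we mean its upper Banach density
$\limsup_{\#I\to\infty}\#(I\cap T)/\#I$, where $I$ runs over intervals.
Fix an ample divisor $H$ on $X$ and a height function $h_{H}\geq1$.

\begin{defn}
Let $U\subset X$ be a dense open subset and let $\psi$ be a real function on $U(K)$ with $\psi=O(h_{H})$.
For $T\subset\Z_{\geq0}$ put
\[
\|\psi\|_{T}=\limsup_{\#I\to\infty}\frac{1}{\#I}\sum_{n\in I\cap T,\ x_{n}\in U}\frac{|\psi(x_{n})|}{h_{H}(x_{n})}.
\]
We say that $\psi$ is \emph{negligible along $T$} if $\|\psi\|_{T}=0$.
When $T=\Z_{\geq0}$ we omit $T$.
\end{defn}

Shrinking $U$ does not change $\|\psi\|_{T}$ (Lemma \ref{lem:wdml}).
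A function $\psi$ is negligible exactly when, for every $\epsilon>0$, we have
$|\psi(x_{n})|\leq\epsilon h_{H}(x_{n})$ outside a set of density zero.

\begin{defn}
For $a\in K$ let $\den_{S}(a)=\sum_{v\notin S}\log\max\{1,|a|_{v}\}$.
A function $R\in K(X)$ is \emph{almost integral along $T$} if
\[
\inf_{S}\|\den_{S}\circ R\|_{T}=0.
\]
\end{defn}

This certainly holds if $R(x_{n})\in\O_{S}$ for some $S$ and all $n\in T$.

\subsection{Slow fibrations}

A subvariety $Y\subset X$ is \emph{totally periodic} if $f^{-q}(Y)=Y$ as sets for some $q\geq1$.
Totally periodic poles contribute only finitely many primes to the denominators of $R(x_{n})$.
There is a second kind of harmless pole.

\begin{defn}
A \emph{slow fibration} is a dominant rational map $\pi\colon X\dashrightarrow B$ to a projective variety such that
\begin{enumerate}
\item $K(B)$ is algebraically closed in $K(X)$;
\item $(f^{q})^{*}K(B)\subset K(B)$ for some $q\geq1$;
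\item $h_{B}\circ\pi$ is negligible along some set of positive density, where $h_{B}$ is an ample height on $B$.
\end{enumerate}
A prime divisor on $X$ is \emph{vertical} for $\pi$ if it does not dominate $B$.
\end{defn}

Conditions (1) and (3) force $\dim B<N$.
We allow $B$ to be a point, and then no divisor is vertical.

\begin{ex}\label{ex:slow}
Let $X=\P^{1}\times\P^{1}$, $f(s,t)=(s^{2},t^{6})$, and $x=(2,2)$.
The orbit is Zariski dense and the first projection is a slow fibration.
For $R=(t+1)/(s+1)$ we have
\[
R(x_{n})=\frac{2^{6^{n}}+1}{2^{2^{n}}+1}\in\Z
\]
for all $n$. The pole $s=-1$ is vertical, and it is not periodic.
\end{ex}

\subsection{Main theorems}

By a \emph{pole} of $R$ we mean a prime divisor $D\subset X$ with $\ord_{D}R<0$.

\begin{thm}\label{thm:main}
For $R\in K(X)$ the following are equivalent.
\begin{enumerate}
\item $R$ is almost integral along some set of positive density.
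\item There is a slow fibration $\pi$ such that every pole of $R$ is totally periodic or vertical for $\pi$.
\end{enumerate}
In particular, {\rm(2)} holds if $R(x_{n})\in\O_{S}$ for a set of $n$ of positive density.
\end{thm}

The proof rests on the next theorem.
For a closed subscheme $Y\subsetneq X$ with local heights $\lambda_{Y,v}\geq0$, put
$h_{Y}=\sum_{v}\lambda_{Y,v}$ and $h_{Y}^{S}=\sum_{v\notin S}\lambda_{Y,v}$.

\begin{thm}\label{thm:gcd}
Let $Y\subset X$ be a closed subscheme of codimension at least two.
\begin{enumerate}
\item We have $\inf_{S}\|h_{Y}^{S}\|=0$.
\item If $Y$ contains no totally periodic subvariety, then $h_{Y}$ is negligible.
\end{enumerate}
\end{thm}

Recall that $f$ is \emph{polarized} if $f^{*}H\sim dH$ for some ample $H$ and some $d\geq2$.
We call $f$ \emph{primitive} if no iterate of $f$ preserves a fibration $X\dashrightarrow B$ with $0<\dim B<N$.

\begin{cor}\label{cor:pol}
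Suppose that $f$ is polarized or primitive. For $R\in K(X)$ the following are equivalent.
\begin{enumerate}
\item For some $S$, we have $R(x_{n})\in\O_{S}$ for a set of $n$ of positive density.
\item Every pole of $R$ is totally periodic.
\item For some $S$, we have $R(x_{n})\in\O_{S}$ for all $n$.
\end{enumerate}
\end{cor}
\begin{proof}
The base of a slow fibration is a point, by definition if $f$ is primitive and by Proposition \ref{prop:pol} if $f$ is polarized.
So (1) implies (2) by Theorem \ref{thm:main}.
Lemmas \ref{lem:poles} and \ref{lem:tp}(1) show that (2) implies (3), and (3) clearly implies (1).
\end{proof}

For polynomial recurrences this takes the following form.

\begin{cor}\label{cor:poly}
Let $f\colon\A^{N}_{K}\longrightarrow\A^{N}_{K}$ be given by polynomials of degree $d\geq2$ whose homogeneous parts of degree $d$
have no common zero in $\P^{N-1}(\KK)$, and let $x\in\A^{N}(K)$ have Zariski dense orbit.
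Let $F\neq0$ and $G$ be coprime polynomials over $K$.
If $G(x_{n})/F(x_{n})\in\O_{S}$ for a set of $n$ of positive density, then
\[
F\circ f^{q}=cF^{d^{q}}\qquad\text{for some $q\geq1$ and $c\in K^{*}$.}
\]
\end{cor}
\begin{proof}
The map $f$ extends to a self-morphism of $\P^{N}$.
Each irreducible factor $F_{0}$ of $F$ defines a pole of $G/F$, which is totally periodic by Corollary \ref{cor:pol}.
Hence $F_{0}\circ f^{q}$ is a constant multiple of a power of $F_{0}$ for all sufficiently divisible $q$.
Comparing degrees shows that the exponent is $d^{q}$.
\end{proof}

Thus, on each residue class modulo $q$, the sequence $1/F(x_{n})$ is itself generated by a polynomial map.
So the quotient $G(x_{n})/F(x_{n})$ again comes from a system of polynomial recurrences,
which is the analogue of the conclusion in Pisot's conjecture.

\begin{cor}\label{cor:int}
Suppose that $f$ is polarized or primitive.
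Let $D$ be a prime divisor which is not totally periodic and let $\Sigma\subset X(K)$ be a set of $(D,S)$-integral points.
Then $\{n\mid x_{n}\in\Sigma\}$ has density zero. If $D$ is periodic, this set is finite.
\end{cor}
\begin{proof}
After enlarging $S$ we have $h_{D}^{S}=0$ on $\Sigma$.
The first assertion now follows from Theorem \ref{thm:div} and Proposition \ref{prop:pol}.
If $f^{q}(D)=D$, we may also assume that $h_{D}^{S}\leq h_{D}^{S}\circ f^{q}$.
If the set were infinite, $h^{S}_{D}(x_{n})$ would therefore vanish on a whole residue class modulo $q$.
This is excluded in the same way.
\end{proof}

\begin{rmk}\
\begin{enumerate}
\item Huang and Xie proved the finiteness in Corollary \ref{cor:int} for invariant curves in $\P^{2}$ that contain no exceptional point,
and asked whether the last hypothesis can be removed \cite[Theorem 1.4 and Question 5.2]{hx}.
The corollary removes it, in every dimension. This application does not use Theorem \ref{thm:gcd}.
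\item Theorem \ref{thm:main} does not say which functions with vertical poles take exactly integral values,
and it says nothing about sets of $n$ of density zero. In the linear case \cite{vdp,cz02} give more on both points.
We do not treat rational self-maps that are not morphisms.
\end{enumerate}
\end{rmk}

\noindent
{\bf Organization of the paper.}
Section \ref{sec:ht} collects facts on heights and on divisors on birational models.
Section \ref{sec:da} contains the only use of the Subspace theorem.
In Section \ref{sec:vol} we prove two estimates for volumes that involve many iterates of $f$ at once.
The first will handle non-periodic subvarieties, and the second will handle periodic ones that are not totally periodic.
We prove Theorem \ref{thm:gcd} in Section \ref{sec:gcd} and Theorem \ref{thm:main} in Section \ref{sec:int}.

\medskip
\noindent
{\bf Convention.}
\begin{itemize}
\item Subvarieties and prime divisors are closed, reduced, and irreducible over $K$.
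\item Absolute values are normalized so that the product formula holds, and $\hn$ is the naive height on $K$ or on $\P^{l}(K)$.
\item Relations between local heights hold up to an $M_{K}$-constant, that is, a family of real numbers $\gamma_{v}$ that vanish for all but finitely many places $v$.
\item An inequality holds \emph{generically} if it holds at all $K$-points of some dense open subset of $X$.
\item We put $\delta=\deg f$, and $T-k=\{n\geq0\mid n+k\in T\}$.
\end{itemize}

\section{Local heights and divisors on models}\label{sec:ht}

We use the local heights $\lambda_{Y,v}$ of closed subschemes from \cite{sil87}, chosen to be nonnegative.
The sum of two ideals corresponds to the minimum of the local heights, and their product corresponds to the sum.
We have $\lambda_{f^{-1}(Y),v}=\lambda_{Y,v}\circ f$.
If $Y\subset Z$ then $\lambda_{Y,v}\leq\lambda_{Z,v}$, and if $\Supp Y\subset\Supp Z$ then $\lambda_{Y,v}\leq C\lambda_{Z,v}$ for some $C$.
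Also $h_{Y}=O(h_{H})$ outside $Y$.

\begin{lem}\label{lem:wdml}
If $Z\subsetneq X$ is closed, then $\{n\mid x_{n}\in Z\}$ has density zero.
\end{lem}
\begin{proof}
By \cite[Corollary 1.5]{bgt}, this set is the union of finitely many arithmetic progressions and a set of density zero.
It contains no infinite progression.
Indeed, every subsequence $(x_{i+qj})_{j\geq0}$ is Zariski dense,
because the images of its closure under $f^{0},\dots,f^{q-1}$ contain all but finitely many $x_{n}$.
\end{proof}

Hence $\|\ \|_{T}$ is a seminorm which depends only on the generic values of a function.
It vanishes on bounded functions, since $h_{H}(x_{n})\to\infty$ by Northcott's theorem.
As $f^{*}H$ is ample, we can fix $b\geq1$ with
\begin{equation}\label{eq:b}
b^{-1}h_{H}\leq h_{H}\circ f\leq b\,h_{H}.
\end{equation}
It follows that
\begin{equation}\label{eq:shift}
b^{-k}\|\psi\|_{T}\leq\|\psi\circ f^{k}\|_{T-k}\leq b^{k}\|\psi\|_{T}\qquad(k\geq0).
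\end{equation}

\begin{lem}\label{lem:tp}
Let $Y\subsetneq X$ be a subvariety.
\begin{enumerate}
\item If $Y$ is totally periodic, there is an $S$ such that $x_{n}\notin Y$ and $h_{Y}^{S}(x_{n})=0$ for all $n$.
\item Otherwise $Y=f^{k}(Y')$ for some $k\geq0$ and some non-periodic subvariety $Y'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The set $Z=\bigcup_{i\geq0}f^{-i}(Y)$ is a proper closed subset with $f^{-1}(Z)=Z$, so the orbit avoids it.
For all but finitely many $v$ we have, with no error terms,
$\lambda_{Z,v}(x)=0$, $\lambda_{Z,v}\circ f\leq C\lambda_{Z,v}$, and $\lambda_{Y,v}\leq\lambda_{Z,v}$.
For these $v$ we get $\lambda_{Y,v}(x_{n})=0$ for all $n$.

(2) We may assume $f^{q}(Y)=Y$ for some $q\geq1$.
Then $f^{-q}(Y)$ has an irreducible component $Y'\neq Y$.
Since $X$ is normal, going-down gives $f^{q}(Y')=Y$.
Thus $f^{qr}(Y')=Y\neq Y'$ for all $r\geq1$, and $Y'$ is not periodic.
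\end{proof}

A \emph{model} is a normal projective variety with a birational morphism to $X$.
A \emph{divisor over $X$} is a $\Q$-Cartier $\Q$-divisor on some model, identified with its pull-backs to higher models.
Intersection numbers, volumes, the pull-back $f^{*}$, and the properties of being effective, nef, or big make sense for such divisors.
We write $A\leq A'$ if $A'-A$ is effective.
A divisor $A$ over $X$ has a height function $h_{A}$, defined generically and up to $O(1)$.
Generically we have $h_{A}=O(h_{H})$ and $h_{f^{*}A}=h_{A}\circ f+O(1)$,
and $h_{A}$ is bounded below if $A$ is effective or big.

The \emph{center} of a divisor over $X$ is the image of its support in $X$.
The divisor is \emph{exceptional} if its center has codimension at least two.
For a closed subscheme $Y\subsetneq X$ with ideal $\I_{Y}$, let $E_{Y}$ be the effective divisor over $X$ cut out by $\I_{Y}$.
Its local heights are the $\lambda_{Y,v}$, and $aH-E_{Y}$ is nef for large $a$.
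If $A$ is effective with center contained in $Y$, then $A\leq eE_{Y}$ for some integer $e\geq1$.

\begin{lem}\label{lem:poles}
Let $R\in K(X)$. Let $\Delta$ be the union of its poles and let $Y$ be the indeterminacy locus of $R\colon X\dashrightarrow\P^{1}$.
There is a constant $C$ such that, outside $\Delta$ and for all $v$,
\[
\log^{+}|R|_{v}\leq C\lambda_{\Delta,v}\qquad\text{and}\qquad
\lambda_{\Delta,v}\leq C(\log^{+}|R|_{v}+\lambda_{Y,v}).
\]
\end{lem}
\begin{proof}
Take a model on which $R$ is a morphism and $E_{\Delta}$, $E_{Y}$ are defined.
Then $\log^{+}|R|_{v}$ is a local height for $R^{*}(\infty)$.
Since $X$ is normal, $R$ is regular outside $\Delta$, and it takes the value $\infty$ on $\Delta\setminus Y$.
So $\Supp R^{*}(\infty)\subset\Supp E_{\Delta}\subset\Supp(R^{*}(\infty)+E_{Y})$.
\end{proof}

We also need to push divisors forward.
Let $G$ be a divisor over $X$.
By flattening, there are models $W,W'$ such that $G$ is defined on $W$ and $f$ lifts to a finite morphism $f'\colon W\longrightarrow W'$.
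Put $f_{*}G=f'_{*}G$.
A multiple of $G$ is principal near each fiber of $f'$, and the norm of a local equation is a local equation of the push-forward.
So $f_{*}G$ is a divisor over $X$ which does not depend on the choices.
The map $f_{*}$ is linear and preserves effectivity, and the center of $f_{*}G$ lies in the image under $f$ of the center of $G$.
The projection formula gives
\begin{equation}\label{eq:proj}
G\cdot(f^{*}A)^{N-1}=f_{*}G\cdot A^{N-1}
\end{equation}
for every divisor $A$ over $X_{\KK}$.

\begin{lem}\label{lem:push}
Let $Y'\subsetneq X$ be a subvariety and let $Y=f(Y')$. Then $E_{Y}\leq Cf_{*}E_{Y'}$ for some integer $C\geq1$.
\end{lem}
\begin{proof}
Choose $f'\colon W\longrightarrow W'$ as above, with $E_{Y'}$ defined on $W$ and $E_{Y}$ defined on $W'$.
It suffices to show that $\Supp E_{Y}\subset f'(\Supp E_{Y'})$.
A finite surjective morphism from a variety to a normal variety is universally open.
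Hence every irreducible component of $X\times_{f,X}W'$ dominates $W'$, and so this fiber product is irreducible.
The proper dominant morphism $W\longrightarrow X\times_{f,X}W'$ is therefore surjective.
Now let $w'\in W'(\KK)$ lie over $y\in Y(\KK)$, and choose $y'\in Y'(\KK)$ with $f(y')=y$.
A point of $W$ over $(y',w')$ lies in $\Supp E_{Y'}$ and maps to $w'$.
\end{proof}

\section{Diophantine approximation}\label{sec:da}

We need the Subspace theorem of Schmidt and Schlickewei in the following form \cite[\S2.2]{vojta87}.

\begin{thm}\label{thm:subspace}
Let $H_{0},\dots,H_{k}\subset\P^{l}_{K}$ be hyperplanes in general position.
For every $S$ and every $\epsilon>0$ we have
\[
\sum_{i=0}^{k}\sum_{v\in S}\lambda_{H_{i},v}\leq(l+1+\epsilon)\hn+O(1)
\]
on $\P^{l}(K)$ outside finitely many hyperplanes.
\end{thm}

The divisor class group $\Cl(X)$ is a quotient of the Picard group of a resolution of $X$.
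So it is finitely generated, by the Mordell--Weil and N\'eron--Severi theorems.
The next proposition is the unit equation argument of Vojta \cite[\S2.4]{vojta87}, written as an inequality.
It is important for us that $u$ and $C$ do not depend on $S$.

\begin{prop}\label{prop:unit}
Let $\Delta\subset X$ be a union of more than $N+\rank\Cl(X)$ distinct prime divisors.
There are a nonconstant $u\in K(X)$ whose divisor is supported on $\Delta$ and a constant $C$ such that, for every $S$, generically
\[
\hn\circ u\leq Ch_{\Delta}^{S}+O(1).
\]
\end{prop}
\begin{proof}
There are $N+1$ rational functions whose divisors are supported on $\Delta$ and linearly independent.
They are algebraically dependent over $K$, so some monomials in them are linearly dependent.
Take a shortest relation
\[
w_{0}+w_{1}+\dots+w_{k}=0,
\]
where the $w_{i}$ are nonzero scalar multiples of distinct monomials.
No ratio $w_{i}/w_{j}$ with $i\neq j$ is constant, so $k\geq2$.
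By minimality $w_{1},\dots,w_{k}$ are linearly independent.
Thus the image of $\varphi=(w_{1}:\dots:w_{k})\colon X\setminus\Delta\longrightarrow\P^{k-1}$ lies in no hyperplane.

Let $H_{1},\dots,H_{k}$ be the coordinate hyperplanes, and let $H_{0}$ be the hyperplane on which the sum of the coordinates vanishes.
By Lemma \ref{lem:poles},
\[
\lambda_{H_{i},v}\circ\varphi=\log\max_{1\leq j\leq k}|w_{j}/w_{i}|_{v}\leq C'\lambda_{\Delta,v}\qquad(0\leq i\leq k).
\]
Sum over $i$ and $v$, using this bound for $v\notin S$ and Theorem \ref{thm:subspace} for $v\in S$. Generically we get
\[
(k+1)\,\hn\circ\varphi\leq(k+\tfrac12)\,\hn\circ\varphi+(k+1)C'h_{\Delta}^{S}+O(1).
\]
Since $u=w_{1}/w_{2}$ satisfies $\hn\circ u\leq\hn\circ\varphi$, the proposition follows.
\end{proof}

\section{Volumes}\label{sec:vol}

In this section $N\geq2$. We use the following standard facts about divisors over $X$.
\begin{enumerate}
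\item[(V1)] If $A$ is nef, then $h^{0}(kA)=k^{N}A^{N}/N!+o(k^{N})$ for large and sufficiently divisible $k$ \cite[\S1.4]{laz}.
\item[(V2)] If $L,P$ are ample and $p=(L^{N-1}\cdot P)/L^{N}$, then $L^{N-i}\cdot P^{i}\leq p^{i}L^{N}$ for $0\leq i\leq N$
(Khovanskii--Teissier, \cite[\S1.6]{laz}).
\item[(V3)] If $A,A'$ are nef, then $\vol(A-A')\geq A^{N}-NA^{N-1}\cdot A'$ (Siu, \cite[\S2.2]{laz}).
\item[(V4)] If $A$ is big and $\eta>0$, there is an effective divisor $\Gamma$ over $X_{\KK}$ such that $A-\Gamma$ is nef and
$(A-\Gamma)^{N}\geq(1-\eta)\vol(A)$ (Fujita, \cite[\S11.4]{laz}).
\end{enumerate}
Siu's inequality has been used to compare heights along orbits in \cite{mw,xie,ma25}.
The way we expand it to second order comes from \cite{yuan,bfj}.

Let $t\geq2$ be an integer and put $m=t^{4}$.
For a vector $c=(c_{0},\dots,c_{m-1})$ of positive rational numbers, define
\[
P_{j}=c_{j}(f^{j})^{*}H,\qquad L=\sum_{j=0}^{m-1}P_{j},\qquad p_{j}=\frac{L^{N-1}\cdot P_{j}}{L^{N}},
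\]
and let $J=J(c)$ be the set of $j$ with $p_{j}\leq t^{-3}$.
Since $\sum_{j}p_{j}=1$, we have
\begin{equation}\label{eq:J}
m-\#J\leq m/t\qquad\text{and}\qquad\sum_{j\in J}(tp_{j})^{2}\leq1/t.
\end{equation}
These bounds hold for every $c$.
Later we choose $c$ according to the heights of the orbit, and this is why we need no information on their growth.

\begin{lem}\label{lem:A}
Let $Y\subset X$ be a closed subscheme of codimension at least two.
For all large $t$ and all $c$, there is an effective divisor $\Theta\sim_{\Q}L$ on $X$ such that
\[
\Theta\geq tc_{j}(f^{j})^{*}E_{Y}\qquad\text{for every $j\in J$.}
\]
\end{lem}
\begin{proof}
Fix an integer $a\geq1$ such that $aH-E_{Y}$ is nef, and let $t>2^{N}a^{2}$.
For $j\in J$ put $E_{j}=tc_{j}(f^{j})^{*}E_{Y}$ and $Q_{j}=taP_{j}$, so that $Q_{j}-E_{j}$ is nef.
We work on a model on which all $E_{j}$ are defined. Let $k$ be large and sufficiently divisible.

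As $Q_{j}$ is ample on $X$, the divisor $kQ_{j}$ has a section which vanishes on no component of $E_{j}$.
Multiplication by this section gives an injection
\[
\frac{H^{0}(kL)}{H^{0}(k(L-E_{j}))}\longrightarrow\frac{H^{0}(k(L+Q_{j}))}{H^{0}(k(L+Q_{j}-E_{j}))}.
\]
Both divisors on the right are nef, so (V1) applies to them.
By (V2) we have $(L+Q_{j})^{N}\leq(1+tap_{j})^{N}L^{N}$.
Since $f$ is finite, $E_{j}$ is exceptional, and hence $L^{N-1}\cdot E_{j}=0$. Therefore
\[
(L+Q_{j}-E_{j})^{N}\geq L^{N}+NL^{N-1}\cdot(Q_{j}-E_{j})=(1+Ntap_{j})L^{N}.
\]
As $tap_{j}\leq1$, the codimension of $H^{0}(k(L-E_{j}))$ in $H^{0}(kL)$ is at most
\[
\bigl(2^{N}(tap_{j})^{2}+o(1)\bigr)h^{0}(kL).
\]
By \eqref{eq:J} we have $\sum_{j\in J}2^{N}(tap_{j})^{2}\leq2^{N}a^{2}/t<1$.
So for large $k$ these subspaces have a common nonzero element $\sigma$.
It is a section of $kL$ on $X$ because $X$ is normal, and we take $\Theta=\mathrm{div}(\sigma)/k$.
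\end{proof}

We call a divisor $F$ over $X$ \emph{balanced} if it is exceptional and
$F\cdot(f^{*}A)^{N-1}=0$ for every divisor $A$ over $X_{\KK}$.

\begin{ex}\label{ex:bal}
If $G$ is exceptional, then $f^{*}f_{*}G-\delta G$ is balanced, by \eqref{eq:proj}.
\end{ex}

\begin{lem}\label{lem:B}
Let $F$ be balanced. For all large $t$, all $c$, and all signs $s_{j}=\pm1$, the divisor
\[
L-t\sum_{j\in J}s_{j}c_{j}(f^{j})^{*}F
\]
is big.
\end{lem}
\begin{proof}
We work over $\KK$.
Write $F=A_{1}-A_{2}$ with $A_{1},A_{2}$ nef, and fix an integer $a\geq1$ such that $aH-A_{1}$ and $aH-A_{2}$ are big.
Let $t>N2^{N}a^{2}$.
Put $F_{j}=ts_{j}c_{j}(f^{j})^{*}F$ for $j\in J$, put $F_{j}=0$ for $j\notin J$, and let
\[
L_{j}=L-\sum_{j\leq i<m}F_{i}\qquad(0\leq j\leq m).
\]
We claim that if $j\in J$ and $L_{j+1}$ is big, then
\begin{equation}\label{eq:step}
\vol(L_{j})\geq\vol(L_{j+1})-N2^{N}(tap_{j})^{2}L^{N}.
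\end{equation}
Since $L_{m}=L$, descending induction and \eqref{eq:J} then give
$\vol(L_{0})\geq(1-N2^{N}a^{2}/t)L^{N}>0$, as required.

The map $f^{*}$ is injective, hence bijective, on numerical classes of $\Q$-Cartier divisors on $X$.
So $L$ is numerically a pull-back by $f^{j+1}$, and so is each $F_{i}$ with $i>j$.
Thus $L_{j+1}\equiv(f^{j+1})^{*}A$ for a big divisor $A$ over $X_{\KK}$.
Given $\eta>0$, choose $\Gamma$ for $A$ as in (V4) and put
\[
M=L_{j+1}-(f^{j+1})^{*}\Gamma\equiv(f^{j+1})^{*}(A-\Gamma).
\]
Then $M$ is nef and $M^{N}\geq(1-\eta)\vol(L_{j+1})$. Since $F$ is balanced,
\[
M^{N-1}\cdot F_{j}=ts_{j}c_{j}\delta^{j}\,\bigl(f^{*}(A-\Gamma)\bigr)^{N-1}\cdot F=0.
\]
Moreover $M\leq L$.
Indeed, $L-M=(f^{j+1})^{*}\Gamma+\sum_{i>j}F_{i}$ has effective push-forward to $X$ because the $F_{i}$ are exceptional,
and $M-L$ is nef over $X$. So $L-M$ is effective by the negativity lemma \cite[Lemma 3.39]{km}.

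Write $F_{j}=V-U$, where $U,V$ are the nef divisors $tc_{j}(f^{j})^{*}A_{1}$ and $tc_{j}(f^{j})^{*}A_{2}$ in a suitable order.
By (V3),
\begin{align*}
\vol(L_{j})&\geq\vol(M+U-V)\geq(M+U)^{N}-N(M+U)^{N-1}\cdot V\\
&\geq M^{N}-NM^{N-1}\cdot F_{j}-N\sum_{i=1}^{N-1}\binom{N-1}{i}M^{N-1-i}\cdot U^{i}\cdot V.
\end{align*}
The divisors $L-M$, $taP_{j}-U$, and $taP_{j}-V$ are pseudo-effective.
Replacing the nef factors one at a time and using (V2), we get
\[
M^{N-1-i}\cdot U^{i}\cdot V\leq L^{N-1-i}\cdot(taP_{j})^{i+1}\leq(tap_{j})^{2}L^{N}\qquad(1\leq i\leq N-1).
\]
Letting $\eta\to0$ proves \eqref{eq:step}.
\end{proof}

\section{Greatest common divisors and orbits}\label{sec:gcd}

In this section we prove Theorem \ref{thm:gcd}. We may assume $N\geq2$, and we keep the notation of Section \ref{sec:vol}.

\begin{lem}\label{lem:window}
Let $t\geq2$ and $m=t^{4}$. Let $\psi$ be a function with $|\psi|\leq C_{0}h_{H}+O(1)$ generically.
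Suppose that for every $c$ we have generically
\begin{equation}\label{eq:window}
t\sum_{j\in J(c)}c_{j}\,|\psi\circ f^{j}|\leq\sum_{j=0}^{m-1}c_{j}\,h_{H}\circ f^{j}+O(1),
\end{equation}
where the open set and the error term may depend on $c$. Then $\|\psi\|\leq(2+C_{0})/t$.
\end{lem}
\begin{proof}
Write $h_{n}=h_{H}(x_{n})$.
For each $n$, let $c_{j}$ be the integral power of $2$ with $h_{n}/h_{n+j}\leq c_{j}<2h_{n}/h_{n+j}$.
By \eqref{eq:b}, only finitely many vectors $c$ occur as $n$ varies.
By Lemma \ref{lem:wdml}, for all $n$ outside a set of density zero we may evaluate \eqref{eq:window} at $x_{n}$, with a uniform error term.
This gives
\[
\sum_{j\in J}\frac{|\psi(x_{n+j})|}{h_{n+j}}\leq\frac{1}{h_{n}}\sum_{j\in J}c_{j}|\psi(x_{n+j})|\leq\frac{2m}{t}+o(1)
\qquad(n\to\infty).
\]
By \eqref{eq:J}, the indices $j\notin J$ contribute at most $C_{0}m/t+o(1)$.
So outside a set of $n$ of density zero, the mean of $|\psi(x_{i})|/h_{i}$ over $n\leq i<n+m$ is at most $(2+C_{0})/t+o(1)$.
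Now average over $n$ in a long interval.
\end{proof}

\begin{prop}\label{prop:bal}
If $F$ is balanced, then $h_{F}$ is negligible.
\end{prop}
\begin{proof}
The height of a big divisor is generically bounded below.
Applying this to the divisors in Lemma \ref{lem:B}, for each of the finitely many choices of signs, gives \eqref{eq:window} for $\psi=h_{F}$ and all large $t$.
Let $t\to\infty$ in Lemma \ref{lem:window}.
\end{proof}

The next proposition says that, along the orbit, almost all of $h_{Y}$ comes from a smaller subscheme unless $Y$ is totally periodic.
The empty subscheme is allowed, with $h_{\emptyset}=0$.

\begin{prop}\label{prop:peel}
Let $Y\subset X$ be a subvariety of codimension at least two which is not totally periodic.
For every $\epsilon>0$ there is a closed subscheme $Z\subsetneq Y$ with $\|h_{Y}-h_{Z}\|<\epsilon$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:tp}(2), it suffices to prove the assertion for non-periodic $Y$, and to show that it passes from a subvariety $Y'$ to $f(Y')$.

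First suppose that $Y$ is not periodic.
Take $t$ so large that Lemma \ref{lem:A} applies, and let $m=t^{4}$.
Choose an integer $e\geq2b^{m}$ and let $Z$ be defined by the ideal
\[
\I_{Y}+\prod_{k=1}^{m}\I_{f^{-k}(Y)}^{\,e}.
\]
We have $Y\not\subset f^{-k}(Y)$ for $k\geq1$, so $Z\neq Y$. We may choose the local heights of $Z$ so that
\[
\lambda_{Y,v}-\lambda_{Z,v}=\max\Bigl\{0,\ \lambda_{Y,v}-e\sum_{k=1}^{m}\lambda_{Y,v}\circ f^{k}\Bigr\}.
\]
The proof of Lemma \ref{lem:window} uses \eqref{eq:window} only for vectors $c$ with $c_{i}/c_{j}\leq2b^{m}$ for all $i,j$, so let $c$ be such a vector.
Fix $v$, put $a_{j}=c_{j}\lambda_{Y,v}\circ f^{j}$, and let $a_{j}^{*}$ be the maximum of $0$ and of the $a_{i}$ with $i\in J$, $i\geq j$.
For $j\in J$ we have
\[
c_{j}(\lambda_{Y,v}-\lambda_{Z,v})\circ f^{j}\leq\max\{0,\,a_{j}-a_{j+1}^{*}\}=a_{j}^{*}-a_{j+1}^{*}.
\]
With $\Theta$ as in Lemma \ref{lem:A}, summation over $j\in J$ gives
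\[
t\sum_{j\in J}c_{j}(\lambda_{Y,v}-\lambda_{Z,v})\circ f^{j}\leq t\max_{j\in J}a_{j}\leq\lambda_{\Theta,v}.
\]
Summing over $v$ and using $\Theta\sim_{\Q}L$, we obtain \eqref{eq:window} for $\psi=h_{Y}-h_{Z}$.
Also $0\leq\psi\leq h_{Y}\leq C_{0}h_{H}$ with $C_{0}$ independent of $t$.
Hence $\|h_{Y}-h_{Z}\|\leq(2+C_{0})/t$, which is less than $\epsilon$ for large $t$.

Now suppose that the assertion holds for $Y'$, and let $Y=f(Y')$.
By Lemma \ref{lem:push}, fix $C$ with $E_{Y}\leq Cf_{*}E_{Y'}$.
Choose $Z'\subsetneq Y'$ such that the effective exceptional divisor $G=E_{Y'}-E_{Z'}$ satisfies $\|h_{G}\|<\epsilon/(Cb\delta)$.
By Example \ref{ex:bal} and Proposition \ref{prop:bal}, the function $h_{f_{*}G}\circ f-\delta h_{G}$ is negligible.
So \eqref{eq:shift} gives
\[
\|h_{f_{*}G}\|\leq b\,\|h_{f_{*}G}\circ f\|=b\delta\,\|h_{G}\|<\epsilon/C.
\]
Let $Z_{0}=f(\Supp Z')$, a proper closed subset of $Y$.
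It contains the center of $f_{*}E_{Z'}$, so $Cf_{*}E_{Z'}\leq eE_{Z_{0}}$ for some integer $e\geq1$.
Thus $E_{Y}\leq Cf_{*}G+eE_{Z_{0}}$.
Let $Z\subsetneq Y$ be defined by $\I_{Y}+\I_{Z_{0}}^{e}$. Since $f_{*}G$ is effective,
\[
\lambda_{Y,v}-\lambda_{Z,v}=\max\{0,\ \lambda_{Y,v}-e\lambda_{Z_{0},v}\}\leq C\lambda_{f_{*}G,v}.
\]
Therefore $\|h_{Y}-h_{Z}\|\leq C\|h_{f_{*}G}\|<\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gcd}]
Both assertions depend only on the support of $Y$.
They are stable under finite unions, as $\|h_{Y}^{S}\|$ does not increase when $S$ grows.
By Noetherian induction we may assume that $Y$ is a subvariety and that the theorem holds for all closed subschemes $Z\subsetneq Y$.

If $Y$ is totally periodic, then (1) follows from Lemma \ref{lem:tp}(1) and (2) is vacuous.
Otherwise let $\epsilon>0$ and take $Z$ as in Proposition \ref{prop:peel}.
Since $\lambda_{Z,v}\leq\lambda_{Y,v}$ for all $v$, we have
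\[
h_{Y}^{S}\leq h_{Z}^{S}+(h_{Y}-h_{Z})+O(1).
\]
Hence $\|h_{Y}^{S}\|\leq\|h_{Z}^{S}\|+\epsilon$ for every $S$, and likewise $\|h_{Y}\|\leq\|h_{Z}\|+\epsilon$.
The induction hypothesis now gives $\inf_{S}\|h_{Y}^{S}\|\leq\epsilon$, and $\|h_{Y}\|\leq\epsilon$ in case (2).
\end{proof}

\begin{ex}
The set $S$ in Theorem \ref{thm:gcd}(1) is needed.
Let $f$ be the map of $\P^{2}_{\Q}$ that squares the coordinates, let $x=(2:3:5)$, and let $Y$ be the totally periodic point $(0:0:1)$.
Then $h_{Y}(x_{n})=2^{n}\log(5/3)+O(1)$, while $\hn(x_{n})=2^{n}\log5$.
\end{ex}

\section{Integral values and orbits}\label{sec:int}

\subsection{Construction of the fibration}

For $T\subset\Z_{\geq0}$ put
\[
K_{T}=\{u\in K(X)\mid\text{$\hn\circ u$ is negligible along $T$}\}.
\]
The usual bounds for the heights of sums, products, inverses, and roots of polynomials show that
$K_{T}$ is a field containing $K$ which is algebraically closed in $K(X)$.
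By the definition and \eqref{eq:shift},
\begin{equation}\label{eq:KT}
K_{T}\subset K_{T'}\ \text{ if }T'\subset T,\qquad\text{and}\qquad(f^{k})^{*}K_{T}\subset K_{T-k}.
\end{equation}

\begin{lem}\label{lem:rec}
Let $T$ have positive density, and let $k_{0}\geq0$ and $r\geq1$.
There are integers $k_{0}<k_{1}<\dots<k_{r}$ such that $T\cap(T-k_{1})\cap\dots\cap(T-k_{r})$ has positive density.
\end{lem}
\begin{proof}
By induction it suffices to treat $r=1$.
Let $\rho>0$ be the density of $T$, attained along a sequence of intervals.
Each of the sets $T-i(k_{0}+1)$, $i\geq0$, has limiting frequency $\rho$ along these intervals.
So their pairwise intersections cannot all have density zero.
An intersection of positive density is, up to a finite set, a translate of $T\cap(T-k_{1})$ with $k_{1}>k_{0}$.
\end{proof}

\begin{thm}\label{thm:div}
Let $T_{0}$ have positive density.
There is a slow fibration $\pi$ such that every prime divisor $D\subset X$ with $\inf_{S}\|h_{D}^{S}\|_{T_{0}}=0$
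is totally periodic or vertical for $\pi$.
\end{thm}
\begin{proof}
Among the subsets $T\subset T_{0}$ of positive density, choose one for which $K_{T}$ has the largest transcendence degree.
As $K_{T}$ is algebraically closed in $K(X)$, we then have $K_{T'}=K_{T}$ for every $T'\subset T$ of positive density.
By \eqref{eq:KT},
\begin{equation}\label{eq:inv}
(f^{k})^{*}K_{T}\subset K_{T}\qquad\text{whenever $T\cap(T-k)$ has positive density.}
\end{equation}
This extension is algebraic, because the two fields have the same transcendence degree.
Such a $k\geq1$ exists by Lemma \ref{lem:rec}.
Let $B$ be a projective variety with function field $K_{T}$ and let $\pi\colon X\dashrightarrow B$ be the induced map.
On a dense open subset of $B$, an ample height is bounded by a multiple of the sum of the heights of finitely many rational functions, up to $O(1)$.
So $h_{B}\circ\pi$ is negligible along $T$, and $\pi$ is a slow fibration.

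Let $D$ be as in the statement, and suppose that it is not totally periodic.
By Lemma \ref{lem:tp}(2), we have $D=f^{k_{0}}(D')$ for a non-periodic prime divisor $D'$.
Let $r>N+\rank\Cl(X)$, choose $k_{1},\dots,k_{r}$ as in Lemma \ref{lem:rec}, and put
\[
T'=T\cap(T-k_{1})\cap\dots\cap(T-k_{r}).
\]
Choose prime divisors $D_{i}$ with $f^{k_{i}-k_{0}}(D_{i})=D'$.
They are distinct because $D'$ is not periodic. Let $\Delta$ be their union.
Since $D_{i}\subset f^{-k_{i}}(D)$ and $T'\subset T_{0}-k_{i}$, the inequality \eqref{eq:shift} gives
\[
\|h_{\Delta}^{S}\|_{T'}\leq\sum_{i=1}^{r}\|h_{D}^{S}\circ f^{k_{i}}\|_{T'}\leq\sum_{i=1}^{r}b^{k_{i}}\|h_{D}^{S}\|_{T_{0}}.
\]
Hence $\inf_{S}\|h_{\Delta}^{S}\|_{T'}=0$.

Take $u$ and $C$ as in Proposition \ref{prop:unit}.
Then $\|\hn\circ u\|_{T'}\leq C\|h_{\Delta}^{S}\|_{T'}$ for every $S$, and so $u\in K_{T'}=K_{T}$.
As $u$ is nonconstant, $\ord_{D_{i}}u\neq0$ for some $i$.
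Thus the valuation $\ord_{D_{i}}$ is nontrivial on $K_{T}$.
By \eqref{eq:inv}, $K_{T}$ is algebraic over $(f^{k_{i}})^{*}K_{T}$, so $\ord_{D_{i}}$ is nontrivial on this subfield too.
But $\ord_{D_{i}}\circ(f^{k_{i}})^{*}$ is a positive multiple of $\ord_{D}$.
Hence $\ord_{D}$ is nontrivial on $K_{T}=K(B)$, which means that $D$ is vertical.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $R$ is almost integral along a set $T_{0}$ of positive density.
Its indeterminacy locus $Y$ has codimension at least two, since $X$ is normal.
For a pole $D$ of $R$, Lemma \ref{lem:poles} gives
\begin{equation}\label{eq:last}
\|h_{D}^{S}\|_{T_{0}}\leq C\bigl(\|\den_{S}\circ R\|_{T_{0}}+\|h_{Y}^{S}\|\bigr),
\end{equation}
with $C$ independent of $S$.
Neither term on the right increases when $S$ grows.
Both have infimum zero, the first by assumption and the second by Theorem \ref{thm:gcd}(1).
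So (2) follows from Theorem \ref{thm:div}.

Conversely, assume (2), and let $h_{B}\circ\pi$ be negligible along a set $T_{0}$ of positive density.
Then $K(B)\subset K_{T_{0}}$.
By the first inequality of Lemma \ref{lem:poles}, it suffices to show that $\inf_{S}\|h_{D}^{S}\|_{T_{0}}=0$ for each pole $D$ of $R$.
If $D$ is totally periodic, this follows from Lemma \ref{lem:tp}(1).
If $D$ is vertical, it is a pole of some $u\in K(B)$.
We have $\den_{S}\circ u\leq\hn\circ u$, which is negligible along $T_{0}$.
So we conclude by applying \eqref{eq:last} and Theorem \ref{thm:gcd}(1) to $u$ in place of $R$. \qed

\subsection{Polarized morphisms}

\begin{prop}\label{prop:pol}
If $f$ is polarized, the base of every slow fibration is a point.
\end{prop}
\begin{proof}
Let $\pi\colon X\dashrightarrow B$ be a slow fibration with $\dim B\geq1$, preserved by $\phi=f^{q}$.
Negligibility does not depend on the ample height, so we may assume that $H$ is very ample and $\phi^{*}H\sim dH$ with $d\geq2$.
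Then $h_{H}(x_{i+qj})=O(d^{j})$ for $0\leq i<q$.

The closures of the general fibers of $\pi$ are geometrically irreducible of dimension $e=N-\dim B$.
Replace $B$ by the closure of this family in the Chow variety of $X$, and let $Z_{\beta}$ be the cycle corresponding to $\beta\in B(\KK)$.
The universal family over $B$ is irreducible and maps birationally onto $X$.
So the $Z_{\beta}$ cover $X$, and there is a dense open $U\subset X$ such that, for $y\in U(\KK)$, the point $\pi(y)$ is the only $\beta$ with $y\in\Supp Z_{\beta}$.
For general $\beta$, the image $\phi(Z_{\beta})$ is again a member $Z_{\beta'}$ of the family, and comparing degrees gives
\begin{equation}\label{eq:chow}
\phi_{*}Z_{\beta}=d^{e}Z_{\beta'}.
\end{equation}
This is a closed condition on $(\beta,\beta')$ and $B$ is projective.
Hence for every $\beta$ there is a $\beta'$ satisfying \eqref{eq:chow}. It is unique, so it is defined over $K(\beta)$.

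Let $\hat h\geq0$ be the canonical height of effective $e$-dimensional cycles \cite[\S2]{zhang}, not divided by the degree.
It is additive and satisfies $\hat h(\phi_{*}Z)=d^{e+1}\hat h(Z)$.
On cycles of a fixed degree it differs by a bounded amount from the height of the Chow form (see \cite{zhang} and \cite[\S4.3]{bgs}).
So $\beta\mapsto\hat h(Z_{\beta})$ is an ample height on $B$, and \eqref{eq:chow} gives $\hat h(Z_{\beta'})=d\,\hat h(Z_{\beta})$.

Fix $0\leq i<q$. Choose $\beta_{0}$ with $x_{i}\in\Supp Z_{\beta_{0}}$, and put $\beta_{j+1}=\beta_{j}'$.
Then $x_{i+qj}\in\Supp Z_{\beta_{j}}$ for all $j$.
If $\hat h(Z_{\beta_{0}})=0$, there are only finitely many $\beta_{j}$ by Northcott's theorem.
This contradicts Lemma \ref{lem:wdml}, since $e<N$.
So $\hat h(Z_{\beta_{0}})>0$, and $\pi(x_{i+qj})=\beta_{j}$ has height $d^{j}\hat h(Z_{\beta_{0}})$ whenever $x_{i+qj}\in U$.
Therefore $h_{B}(\pi(x_{n}))/h_{H}(x_{n})$ is bounded below by a positive constant outside a set of density zero.
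Thus $h_{B}\circ\pi$ is not negligible along any set of positive density, a contradiction.
\end{proof}

Our proof of Theorem \ref{thm:gcd} averages over many consecutive iterates, so it gives no information on a single $n$.
In view of \cite{cz02,sil93}, we expect the following question to have a positive answer.

\begin{que}
Does Corollary \ref{cor:pol} remain true if, in {\rm(1)}, we only require the set of $x_{n}$ with $R(x_{n})\in\O_{S}$ to be Zariski dense?
\end{que}

\end{document}
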